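# Lower Bounds for Transitive Closure Logic and Dynamic Logic: a Covering Approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that first-order logic with transitive closure cannot express that a finite, connected, locally ordered graph has an even number of vertices. Hence it cannot define a linear order on such graphs. This holds already for degree four. As a consequence, the dynamic logic of nondeterministic regular programs is strictly weaker than its extension by a Boolean stack, for every vocabulary with two unary function symbols or one function symbol of higher arity. This settles a problem left open in the book of Harel, Kozen and Tiuryn. The proof constructs for each formula a transformation of graphs into finite covers on which the formula reduces to quantifier-free statements about the original graph. The main difficulty is to control several pebbles that move together and can test whether they meet.

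## 1. Introduction

### 1.1. Background and motivation

On ordered structures, transitive closure logic FO(TC) captures nondeterministic logarithmic space [Imm87, Imm88]. On unordered sets it cannot even express parity. Pointer structures lie in between. They have no global order, but the edges leaving a vertex are distinguished, and every vertex can be reached from a root. Such graphs are called *connected* and *locally ordered*.

A recursive program can use the local order to enumerate the vertices, and so obtains a linear order. So can FO(TC), if it is supplied with numbers [EI95]. The question is whether iteration, nondeterminism and negation suffice on their own. We prove that they do not.

**Theorem A.** *No sentence of FO(TC) expresses, on the finite connected locally ordered graphs of degree four, that the number of vertices is even. No formula of FO(TC) defines a linear order on all these graphs, even with parameters.*

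The same question arises for logics of programs. Let DL be the first-order dynamic logic of regular programs, and DL(bstk) its extension by a stack of bits. For *deterministic* programs the stack is known to add expressive power when the vocabulary has two unary function symbols or one of higher arity. The nondeterministic case is recorded as open in [HKT00, Chapter 15].

**Theorem B.** *Let the vocabulary contain two unary function symbols or a function symbol of arity at least two. Then some formula of DL(bstk) is equivalent to no formula of DL. This remains true over finite structures, and when DL is extended by rich tests and random assignments.*

Neither result uses an assumption from complexity theory.

### 1.2. Related work

Cook and Rackoff [CR80] proved that deterministic jumping automata cannot explore locally ordered graphs. They used groups of small exponent, in which every repeated sequence of moves soon closes a cycle. Periodic groups also underlie the separation of deterministic from nondeterministic dynamic logic in [ST83]. Hofmann and Schöpp [HS09] extended the result of [CR80] to deterministic transitive closure logic, using iterated wreath products. We take the use of periodicity from this line of work.

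These arguments do not extend to nondeterminism. Hofmann and Ramyaa [HR13] showed that nondeterministic jumping automata can order the graphs used in [CR80] and [HS09], as well as many other Cayley graphs, and left the general case open. Etessami and Immerman showed that FO(TC) with counting captures nondeterministic logarithmic space on two-way locally ordered graphs [EI00]. The lower bounds for FO(TC) in [GM96] and [EI00] rely on symmetries of the structure. A rooted, connected, locally ordered graph has no nontrivial automorphism.

In dynamic logic, a stack of *data values* is known to add power in the presence of a binary function symbol [Tiu84]. The reason is that such a stack permits the computation of terms that no regular program can compute. A Boolean stack yields no new terms.

Our covers are permutation voltage covers in the sense of [GT77]. Lemma 4.1 is a form of the theorem that a free group remains large when high powers of finitely many elements are killed [Lac07, OO08]. We prove it by the method of Baumslag and Pride [BP78], since we need to control the index.

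### 1.3. Technical contributions

We do not play a game on a fixed class of graphs. Instead, we adapt the graphs to the formula. Given a formula φ, we construct a transformation Θ that replaces every vertex of a graph Ω by a fixed odd number of vertices. The meaning of φ in ΘΩ is then given by quantifier-free formulas about Ω.

A transitive closure over k-tuples describes the motion of k pebbles. While the pebbles are far apart, a loop of this motion multiplies them by an element of Fᵏ, where F is a free group. If the loops generate an abelian group, we pass to a cover in which they have bounded order. If they generate a non-abelian group, we pass to a cover in which one pebble can be relocated at will, *without any two pebbles coming close on the way*. The position of that pebble can then be forgotten, and we proceed by induction on k. The second construction, the Mixing Lemma 5.1, is the main new ingredient.

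### 1.4. Plan of the paper

Section 2 fixes the structures and Section 3 introduces covers. Sections 4 and 5 construct the periodic and the mixing covers. Section 6 combines them to eliminate transitive closure, and Section 7 derives Theorems A and B. Section 8 records two extensions.

## 2. Preliminaries

### 2.1. Frames

Let F be the free group on a and b, and let |w| be the reduced length of w ∈ F. A *frame* is a finite set Ω with a transitive right action of F and a base point c. We view it as a structure with the constant c and the unary functions a, b, a⁻¹, b⁻¹. The logic FO(TC) extends first-order logic by the reflexive transitive closure of definable relations on tuples. Parameters, nesting and negation are unrestricted.

The *distance* between x and y is the least |w| with xw = y. The *girth* of Ω is the least length of an element w ≠ 1 that fixes some point. A tuple x̄ = (x₁,…,x_k) is *r-spread* if the points x₁,…,x_k, c are pairwise at distance greater than r.

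A statement holds in *almost all* frames if it holds in all frames of sufficiently large girth. Constants and bounds never depend on the frame. Balls of bounded radius have bounded size, whereas |Ω| is at least the girth. So in almost all frames we can choose a bounded number of points far from each other and from a bounded number of given points.

### 2.2. Basic relations

A *sort* is a finite family (k_q), q ∈ Q, of natural numbers. In a frame Ω it denotes the disjoint union of the *components* {q} × Ω^{k_q}. Its *dimension* is the largest k_q.

Suppose that a relation between sorts is given in each frame. It is *basic* if, for each choice of components, one quantifier-free formula defines it in almost all frames. A *basic digraph* is a sort with a basic binary relation.

**Lemma 2.1 (Quantifier Elimination).** *A relation that is first-order definable from basic relations is basic. A quantifier-free sentence has the same truth value in almost all frames.*

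**Proof.** Every atom can be written as uw = u′, where u and u′ are variables or c. In almost all frames, uw = u holds exactly when w = 1. This proves the second claim.

For the first, consider ∃x applied to a conjunction of literals, and remove the atoms xw = x as just explained. If a positive literal containing x remains, it determines x and we substitute. Otherwise x only has to avoid a bounded number of points, which is possible in almost all frames. □

### 2.3. Free groups

We use the basic theory of free groups [LS77], including Schreier bases and the following facts.

**(F1)** Let p be a prime. Every finite set of nontrivial elements of F is disjoint from some normal subgroup N such that F/N is a finite p-group. The frame F/N is a Cayley graph, and we can make its girth arbitrarily large.

**(F2)** Every w ≠ 1 has the form σρⁿσ⁻¹, where n ≥ 1 and ρ is cyclically reduced and not a proper power. We call ρ a *root* of w. The centralizer of ρ is ⟨ρ⟩. Further, wⁿ = w′ⁿ with n ≥ 1 implies w = w′.

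**(F3)** A non-abelian subgroup of F contains two non-commuting elements that can be written as in (F2) with the same σ. Indeed, the possible σ are the vertices of the axis of w in the Cayley tree. If two axes are disjoint, then the axis of the product meets both [CM87].

We also use the following theorem of Bogopolski and Ventura, which holds in all torsion-free hyperbolic groups [BV11].

**(F4)** Let w₁,…,wₙ, w′₁,…,w′ₙ ∈ F. Suppose that U(w₁,…,wₙ) is conjugate to U(w′₁,…,w′ₙ) for every group word U. Then there is f ∈ F with w′ᵢ = f⁻¹wᵢf for all i.

## 3. Covers

Let Π be the free group on a, b, τ_a, τ_b. It acts on every frame: a and b act as given, and τ_s exchanges c and cs and fixes all other points. Each generator of Π moves each point by distance at most one.

**Lemma 3.1 (Permutations).** *Every permutation of a frame is induced by an element of Π.*

**Proof.** Write x ∼ y if x = y or the transposition (x y) is induced. This is an F-invariant equivalence relation. Since c ∼ ca and c ∼ cb, the class of c is F-invariant, so it is the whole frame. □

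Let Z be a frame with base point z₀, whose elements we call *colours*. Let every edge (z,s), with z ∈ Z and s ∈ {a,b}, carry a *label* ν(z,s) ∈ Π. For a frame Ω we let F act on Z × Ω by

$$(z,x)\,s=(zs,\ x\,\nu(z,s)).$$

Then (z,x)w = (zw, xν(z,w)), where ν(z,w) is the product of the labels along the path w from z. An edge crossed backwards contributes the inverse of its label. We call x the *position* of (z,x), and take (z₀,c) as base point.

**Definition 3.2.** The pair Θ = (Z,ν) is a *cover* if |Z| is odd and this action is transitive for every frame Ω. The resulting frame is denoted by ΘΩ. The *girth* of Θ is that of Z. A *tower* is a composition Θ₁⋯Θₙ of covers, and its girth is that of the outermost cover Θ₁.

For a tower Θ, the universe of ΘΩ again has the form Z × Ω with |Z| odd. The girth of ΘΩ is at least the girth of Θ.

**Lemma 3.3 (Translation).** *Let Θ be a tower.*

*(i) For every first-order formula φ and every tuple z̄ of colours there is a first-order formula that holds of x̄ in Ω exactly when φ holds of (z̄,x̄) in ΘΩ.*

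*(ii) There is ℓ such that adjacent points of ΘΩ have positions at distance at most ℓ. In particular, if x̄ is ℓr-spread then (z̄,x̄) is r-spread.*

**Proof.** It suffices to treat one cover. For (i), the action of each element of Π is first-order definable in Ω. This translates the atoms. A quantifier over Z × Ω becomes a finite disjunction or conjunction of quantifiers over Ω. For (ii), let ℓ bound the lengths of the labels. □

We adopt the following convention. *Whenever a cover or tower Θ is chosen, its girth is taken so large that the statements already established for almost all frames hold in every ΘΩ.* Only finitely many such statements are needed at each choice.

For a basic digraph 𝒢 we define 𝒢Θ by (𝒢Θ)(Ω) = 𝒢(ΘΩ). By Lemmas 2.1 and 3.3, this is a basic digraph of the same dimension. Its components are the pairs (q,z̄), which we say lie *over* q.

We can now state the main technical result.

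**Theorem 3.4 (Collapse).** *For every formula φ of FO(TC) there are towers Θ of arbitrarily large girth such that the relation defined by φ in ΘΩ is basic in Ω.*

**Example 3.5.** Consider the program (x := xa)\*. If aⁿ acts trivially on ΘΩ, then its input/output relation is the disjunction of the equations y = xaⁱ for i < n. No such bound exists for the program

$$\big((x,y):=(xa,ya)\ \cup\ (x,y):=(xb,yb)\big)^*.$$

On a Cayley graph this program even defines the group multiplication. For it we need a cover in which so much is reachable that only the colours of distinct points matter. □

## 4. Periodic covers

**Lemma 4.1 (Periodicity).** *Let W ⊆ F be finite. There are covers Θ of arbitrarily large girth, with all labels in F, such that for some n ≥ 1 every wⁿ with w ∈ W acts trivially on every ΘΩ.*

**Proof.** We may assume that 1 ∉ W. By (F1), choose a finite 3-group G = F/N of large girth in which each w ∈ W has order n_w > |W|. Consider the elements g w^{n_w} g⁻¹, where w ∈ W and g runs through representatives of the cosets of ⟨w⟩ in G. Call them ρ₁,…,ρ_m. Then m < |G|, and every conjugate of w^{n_w} in F is conjugate in N to some ρ_l.

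The group N is free of rank |G| + 1, so some epimorphism N → ℤ kills all ρ_l. Choose a basis t, y₁,…,y_{|G|} of N such that t maps to 1 and each yᵢ to 0. Put y_{i,j} = tʲyᵢt⁻ʲ. For some D, each ρ_l is a word in the y_{i,j} with |j| ≤ D.

For K > 2D, let N_K be the kernel of N → ℤ/K. It is free on t^K and the y_{i,j} with 0 ≤ j < K. Define ψ : N_K → F by

$$\psi(t^K)=a,\qquad \psi(y_{i,j})=b^{e_{i,j}},$$

where e_{i,j} = 0 unless D ≤ j < K − D. Then also ψ(y_{i,j}) = 1 for −D ≤ j < 0 and for K ≤ j < K + D. So for 0 ≤ j < K the element ψ(tʲρ_l t⁻ʲ) is a power of b, whose exponent is a linear form in the e_{i,j}.

We have mK linear forms in |G|(K − 2D) unknowns. For a large odd K they have a common integer zero with greatest common divisor 1. With this choice ψ is onto, and it kills every conjugate in F of every w^{n_w}.

Let Z be the frame of right cosets of N_K. Its size |G|K is odd, and its girth is at least that of G. Choose coset representatives g_z with g_{z₀} = 1, and put ν(z,w) = ψ(g_z w g_{zw}⁻¹). The stabilizer N_K of z₀ acts on {z₀} × Ω through ψ, so ΘΩ is transitive. Each w^{n_w} fixes all colours and has trivial label at each of them. So we can take n = |G|. □

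The next corollary allows us to impose periodicity after a cover has been fixed.

**Corollary 4.2 (Relative Periodicity).** *Let Θ be a cover and W ⊆ F be finite. There are covers Θ′ of arbitrarily large girth such that for some n ≥ 1 every wⁿ with w ∈ W acts trivially on every ΘΘ′Ω.*

**Proof.** The element w^{|Z|!} fixes every colour z of Θ and acts on the positions by some π_{w,z} ∈ Π. Delete the letters τ_a and τ_b from these words, and apply Lemma 4.1 to the resulting elements of F. This gives Θ′ and an exponent n₀.

The deletion does not change the action of a word on points far from the base point. Hence the n₀-th power of π_{w,z} fixes every point of Θ′Ω outside a ball of bounded size. Its order is therefore bounded. □

## 5. Mixing covers

The group Fᵏ acts coordinatewise on k-tuples. We refer to the coordinates as *pebbles*, and write h_j for the j-th entry of h ∈ Fᵏ. This section proves the following lemma.

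**Lemma 5.1 (Mixing).** *Let 𝒮 be a finite family of finite subsets of Fᵏ, each closed under inverses and generating a non-abelian group. Let r be given. Then there are covers Θ of arbitrarily large girth, each with a constant r′, that have the following property.*

*For every S ∈ 𝒮 and z̄ ∈ Zᵏ there is a pebble i such that, whenever x̄, x̄′ ∈ Ωᵏ are r′-spread and differ only in coordinate i, some sequence of elements of S takes (z̄,x̄) to (z̄,x̄′) through r-spread tuples of ΘΩ.*

If 𝒮 is empty, any cover from Lemma 4.1 will do. So assume that it is not.

### 5.1. Separating the pebbles

Let H be the group generated by some S ∈ 𝒮. We number its pebbles so that the first projection of H is non-abelian. We may further assume:

(∗) If h_j is conjugate to h₁ for all h ∈ H, then h_j = h₁ for all h ∈ H.

Indeed, for such j, (F4) gives f_j with h_j = f_j⁻¹h₁f_j for all h. Put f_j = 1 for the other pebbles. Replace S by fSf⁻¹ and each tuple p̄ by p̄f⁻¹. This moves points and positions by a bounded distance, so it only changes r and r′. It also preserves the property that two tuples have the same colours and differ only in coordinate i.

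Let G = F/N be finite, and view it as a Cayley graph. For y ∈ G and w ∈ N, let [y,w] be the integer vector that records the net number of times the closed path w from y crosses each edge.

A *task* is a pair (H,ȳ), with H as above and ȳ ∈ Gᵏ. It determines the group H₀ = H ∩ Nᵏ and the additive maps

$$L_j(h)=[y_j,h_j]\qquad(h\in H_0).$$

Pebble j is *moving* if h_j ≠ 1 for some h ∈ H. It is a *twin* if y_j = y₁ and h_j = h₁ for all h ∈ H. In particular, pebble 1 is a twin.

**Lemma 5.2 (Separation).** *There are finite 3-groups G = F/N of arbitrarily large girth such that the following hold for every task.*

*(i) L_j ≠ 0 if j is moving.*

*(ii) L_j ≠ L₁ if j is not a twin.*

*(iii) There are g, g′ ∈ H₀ with g₁ = σρⁿσ⁻¹ and g′₁ = σρ′^{n′}σ⁻¹, such that the paths ρⁿ and ρ′^{n′} from y₁σ run a positive number of times around two simple cycles with different edge sets.*

**Proof.** We first observe that for a fixed root ρ, of order o in G, the closed paths ρ^o are simple cycles, provided that N avoids a certain finite set. Suppose that ρⁱα and ρ^{i′}α′ agree in G, where α and α′ are proper prefixes of ρ. Then α′α⁻¹ commutes with ρ in G. By (F2), it commutes with ρ in F only if α′ ∈ ⟨ρ⟩α, that is, only if α = α′. So if N avoids the nontrivial commutators [α′α⁻¹,ρ], then α = α′ and i ≡ i′ modulo o.

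For each H we now select finitely many elements:

- for each moving j, an element with nontrivial j-th entry;
- for each j where this is possible, an element h with h_j not conjugate to h₁;
- two elements whose first entries are as in (F3), with common conjugator σ and roots ρ and ρ′.

By (F1), choose N so that the observation applies to roots of all nontrivial entries of these elements, including ρ and ρ′.

The cycles of ρ and ρ′ through a given vertex have different edge sets, since otherwise ρ and ρ′ would have a nontrivial common power. So each of the two contains an edge that the other does not, and they are linearly independent modulo 3.

Now replace N by N³[N,N]. The observation still applies, and G is still a finite 3-group. The kernel of the map from the new group to the old one is the cycle space modulo 3 of the old graph. In it, the two cycles generate the subgroups of order 3 of ⟨ρ⟩ and ⟨ρ′⟩. Hence ⟨ρ⟩ ∩ ⟨ρ′⟩ = 1 in the new G.

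The |G|-th powers of the selected elements lie in H₀. This gives (i) and (iii). For (ii) we distinguish two cases.

Suppose that h_j is not conjugate to h₁ for the selected h, and put h′ = h^{|G|}. If one of these entries is trivial, then exactly one of L₁(h′) and L_j(h′) is zero. Otherwise both are positive multiples of oriented simple cycles. If they were equal, then h′₁ and h′_j would spell the same cyclic word. By (F2), h₁ and h_j would then be conjugate.

In the remaining case h_j = h₁ for all h, by (∗). Suppose that L_j = L₁. Then the oriented cycles of ρ through y₁σ and through y_jσ coincide. Since ρ is not a proper power, this forces (y₁σ)⁻¹(y_jσ) ∈ ⟨ρ⟩ in G. The same holds for ρ′. Hence y_j = y₁, and j is a twin. □

### 5.2. Construction of the cover

Fix G as in Lemma 5.2, of girth greater than r. For each task fix g and g′ as in (iii). Also fix h ∈ H₀ such that

$$L_j(h)\ne0\ \text{ for all moving } j,\qquad L_j(h)-L_1(h)\ne0\ \text{ for all non-twins } j.$$

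Such h exists, because a finitely generated free abelian group is not a finite union of subgroups of infinite index.

**Levels.** Choose integer weights θ on the edges of G whose linear extension is nonzero on all the vectors just displayed, and on L₁(g) and L₁(g′), for all tasks. Let F act on G × ℤ by

$$(y,l)\,s=(ys,\ l+\theta(y,s))\qquad(s\in\{a,b\}).$$

We call l the *level*. For an edge e of G, let (e,l) be its lift whose source has level l.

For a given task, h fixes each y_j and adds the *speed* v_j = θ(L_j(h)) to the level of pebble j. Put v = v₁. Then v_j ≠ 0 exactly when j is moving, and v_j = v exactly when j is a twin.

Let u = gg′g⁻¹g′⁻¹. Every entry of u describes a closed path in G × ℤ, from any vertex.

**Lemma 5.3 (Top Edge).** *For each task there are an edge e of G and an integer λ such that the path u₁ from (y₁,0) has net crossing number ±1 on (e,λ), and 0 on (e,λ′) for all λ′ > λ.*

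**Proof.** The contributions of σ and σ⁻¹ cancel. Let e lie on the cycle of ρ but not on that of ρ′. Each round of the first cycle changes the level by the same nonzero amount. So the path ρⁿ crosses distinct lifts of e, once each and in the same direction, at a nonempty set A of levels.

The paths ρ′^{±n′} cross no lift of e. The path ρ⁻ⁿ crosses the lifts at the levels A + θ(L₁(g′)), in the opposite direction. This set differs from A. Take for λ the largest level that lies in exactly one of the two sets. □

For each task, write h and u as words over S, and use the reversed words for their inverses. Choose Δ ≥ max(1, r·max|θ|) such that, while any of these words is read, no pebble ever deviates by more than Δ from its initial level. In particular, all speeds and all λ have absolute value at most Δ. Put C = 100Δ.

**Marks.** A *gadget* is a set of four consecutive positive integers. We allocate 3k + 1 gadgets to each task, so that all gadgets are pairwise disjoint. If n belongs to a gadget of a task with data e, λ, v, then the n-th *mark* is the edge

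$$\varepsilon_n=(e,\ vC^n+\lambda).$$

The absolute value of its level lies between Cⁿ − Δ and ΔCⁿ + Δ. So the marks are far apart.

Let P be a prime greater than C^{n+2} for all allocated n. From now on we read levels modulo P, and we put Z = G × ℤ/P with base point (1,0). The action on Z is transitive, since h₁ shifts the level by v, which is nonzero modulo P. The size of Z is odd, and its girth is at least that of G.

**Labels.** All unmarked edges get the label 1. Consider a gadget with least element n₀, and for each of its elements n put

$$\kappa_n=h^{\,C^n-C^{n_0}}\;u\;h^{-(C^n-C^{n_0})}.$$

Follow the first entry of κₙ from the colour (y₁, vC^{n₀}). The outward path stays within Δ of the levels vm with C^{n₀} ≤ m ≤ Cⁿ. So it meets only the marks ε_{n₀},…,εₙ, and it meets εₙ only after its last crossing of the others. The loop u₁ then meets only εₙ, with net crossing number ±1.

If φₙ denotes the label of εₙ, the whole path therefore has the label πφₙ^{±1}π⁻¹, where π is a word in the labels of the earlier marks of the gadget. We choose the four labels φₙ successively so that these four paths have the labels a, b, τ_a, τ_b.

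Closed paths at one colour now realize all of Π. So Θ = (Z,ν) is a cover.

### 5.3. Correctness of the construction

Fix S and z̄. They determine a task (H,ȳ). We treat the base point of ΘΩ as an additional pebble 0, which is not a twin and has level 0 and speed 0.

Since P > 3kΔ, there is a twin i such that no twin lies between 1 and 3Δ levels above it. This is the pebble required by Lemma 5.1.

Apply a power of h, with exponent less than P, that brings pebble i to level 0. Let d_j be the level of pebble j at that moment. After m further applications of h, which we call *time m*, pebble j is at level d_j + v_jm. A twin j is *close* if d_j is within 3Δ of 0. Twins have equal speeds, so by the choice of i every close twin has −3Δ ≤ d_j ≤ 0.

A gadget {n₀,…,n₀+3} of the task is *good* if the following hold modulo P.

**(A)** For every non-twin j and every integer m with C^{n₀} ≤ m ≤ C^{n₀+3}, the levels d_j + v_jm and vm differ by more than 3Δ.

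**(B)** For every moving j that is not a close twin, and every n in the gadget, d_j + v_jCⁿ differs by more than Δ from the level of every mark.

**Lemma 5.4 (Good Gadget).** *Some gadget of the task is good.*

**Proof.** In both cases below we subtract two violations. This eliminates d_j, and P is so large that the resulting estimate holds in ℤ.

If j violates (A) at times m and m′, then |(v_j − v)(m − m′)| ≤ 6Δ. Since v_j ≠ v, pebble j spoils at most one gadget. There are at most k non-twins, including pebble 0.

Suppose that j violates (B) at indices n ≠ n′, with the marks ε_l and ε_{l′}. Let w and w′ be the nonzero speeds v of the tasks that own these marks. Then

$$\big|v_j(C^n-C^{n'})-wC^l+w'C^{l'}\big|\le4\Delta .$$

The expression is a multiple of C, so it is zero. Since its coefficients are small compared with C, we obtain the polynomial identity

$$v_j(X^n-X^{n'})=wX^l-w'X^{l'}.$$

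If l = n, then v_j = w = v and d_j is within 2Δ of 0. So j is a close twin, which is excluded. Hence l = n′. A violation at a third index n″ would likewise give l = n″. So j spoils at most two gadgets.

In total at most 3k gadgets are spoiled. □

**Proof of Lemma 5.1.** Fix a good gadget with least element n₀. Bring both (z̄,x̄) and (z̄,x̄′) to time C^{n₀}. This takes a bounded number of steps. So if r′ is large, all positions stay far apart, and all tuples on the way are r-spread by Lemma 3.3(ii). The two resulting tuples again have the same colours and differ only in the position of pebble i. Since S is closed under inverses, it suffices to join these two.

*The effect of κₙ.* Let I be the set of twins j with d_j = 0. Thus i ∈ I. For each n in the gadget, κₙ restores all colours, and it acts on the positions as follows.

- On the pebbles in I it acts by the corresponding generator of Π.
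- For a close twin with d_j < 0, the loop u₁ meets no mark other than εₙ. Its net crossing number there is that of (e, λ − d_j) in Lemma 5.3, which is 0.
- For any other moving pebble, the loop u_j meets no mark, by (B).

In the last two cases the labels of the outward and return paths cancel. So κₙ fixes every pebble outside I.

By Lemma 3.1, some word in the κₙ^{±1} applies to the pebbles in I the transposition that exchanges the two positions of pebble i. These two positions differ from those of all other pebbles. So this word takes the first tuple to the second.

*Absence of collisions.* The word has unbounded length, so we must check that all intermediate tuples are r-spread. Consider two distinct pebbles j and j′ among 0,…,k.

- Suppose that neither is in I. Both return to their initial points after each κₙ^{±1}. So their positions stay within a bounded distance of the initial ones, and the pebbles stay more than r apart if r′ is large.
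- Suppose that j ∈ I and j′ is a twin. They start at distinct points and are always multiplied by the same element of F. So they remain distinct and lie over the same element of G. Their distance is then at least the girth of G, which exceeds r.
- Suppose that j ∈ I and j′ is not a twin. At every moment there is a time m in the range of (A) such that their levels are within Δ of vm and of d_{j′} + v_{j′}m, respectively. By (A) the levels differ by more than Δ ≥ r·max|θ|. So the distance exceeds r.

This concludes the proof. □

## 6. Elimination of transitive closure

### 6.1. A normal form

Let 𝒢 be a basic digraph of dimension k ≥ 1. Its components of dimension k, and their vertices, are called *top*. The group Fᵏ ⋊ Sym(k) acts on k-tuples by multiplying and permuting their entries.

**Definition 6.1.** A top component q is *loose* if there are r and i such that, in almost all frames, (q,x̄) reaches (q,x̄′) whenever x̄ and x̄′ are r-spread and differ only in coordinate i.

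It is *governed* by a finitely generated subgroup Γ of Fᵏ ⋊ Sym(k) if the following hold.

**(G1)** For every γ ∈ Γ there is r such that, in almost all frames, (q,x̄) reaches (q,x̄γ) whenever x̄ is r-spread.

**(G2)** There is r such that, in almost all frames, if a path of r-spread top vertices leads from (q,x̄) to (q,x̄′), then x̄′ ∈ x̄Γ.

By Lemma 3.3(ii), if q is loose in 𝒢, then all components over q are loose in 𝒢Θ.

**Lemma 6.2 (Normal Form).** *There are covers Θ of arbitrarily large girth such that every top component of 𝒢Θ is loose or governed.*

**Proof.** Let r₀ bound |w| for all atoms uw = u′ in the formulas that define the edges. Consider 2r₀-spread tuples x̄ and ȳ in a frame of girth greater than 2r₀. The true equations xᵢw = y_j with |w| ≤ r₀ form a *pattern*, that is, a partial injection i ↦ j with one word for each matched pair. Whether there is an edge from (q,x̄) to (q′,ȳ) depends only on q, q′ and the pattern.

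The *control graph* has the top components as vertices. It has an arc from q to q′ for each pattern that yields an edge. A pattern whose injection is total is an element of Fᵏ ⋊ Sym(k).

For each top component q we put finitely many words into a set W, as described in the two cases below. We then take Θ and n from Lemma 4.1.

*Case 1: some closed walk at q contains a pattern that is not total.* The composite partial injection is not total. Repeating the walk, we may assume that it is the identity on a proper subset J of {1,…,k}. Put into W the words by which the coordinates in J are multiplied. Repeat the walk n times, and let s be the length of the result.

The patterns along this walk link the pairs (time, coordinate) into *threads*. Choosing a point of ΘΩ at one place of a thread determines its other points, all within distance sr₀. The threads that meet both time 0 and time s are those of J, and they return to their initial coordinate and point.

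Let p̄ and p̄′ be tuples of ΘΩ that agree on J. Assume that the entries of p̄, the entries of p̄′ outside J, and the base point are pairwise more than (2s + 2)r₀ apart. Fix the threads that meet time 0 by p̄, and those that meet time s by p̄′. Fix the remaining threads at fresh points that are equally far from all these points and from each other. Then different threads stay more than 2r₀ away from each other and from the base point. So exactly the prescribed patterns occur, and (q,p̄) reaches (q,p̄′).

Any two sufficiently spread tuples that differ only in a coordinate i ∉ J can be joined in this way through a third tuple with fresh entries outside J. Hence all components over q are loose.

*Case 2: all closed walks at q consist of total patterns.* Their products form a submonoid M of Fᵏ ⋊ Sym(k). Let Γ be the group generated by M.

This group is generated by a finite subset of M. To see this, choose for each p in the strongly connected component of q walks α_p from q to p and β_p from p to q, empty for p = q. Take the products α_pβ_p, and α_p e β_{p′} for the arcs e from p to p′ in this component.

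For each of these generators γ, put the entries of γ^{k!} ∈ Fᵏ into W. On tuples of ΘΩ, the inverse of γ then acts as a fixed positive power of γ. So each element of Γ acts as a fixed element of M. A fixed walk can be followed from every sufficiently spread tuple. Hence (G1) holds for q and Γ in the frames ΘΩ. So does (G2), with r = 2r₀.

The stabilizer in Γ of a tuple z̄ of colours has finite index, so it is finitely generated. Since the labels of Θ lie in F, it acts on the positions through a homomorphism to Fᵏ ⋊ Sym(k). By Lemma 3.3(ii), the image governs (q,z̄). □

### 6.2. Induction on the dimension

**Lemma 6.3 (Reachability).** *For every basic digraph 𝒢 there are towers Θ of arbitrarily large girth such that reachability in 𝒢Θ is basic.*

**Proof.** We use induction on the dimension k. If k = 0, then 𝒢 is the same finite graph in almost all frames, and any cover of large girth will do.

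Let k ≥ 1. By Lemma 6.2 we may assume that each top component q is loose or governed by a group Γ_q. Let Q be the set of top components. For those that are not loose, put H_q = Γ_q ∩ Fᵏ. This group has finite index in Γ_q, so it is finitely generated. Call such a component *rigid* if H_q is abelian.

*Step 1: the non-abelian components.* For each non-abelian H_q choose a finite generating set closed under inverses. Choose r so that (G1) holds with r for all these generators. Lemma 5.1 gives a cover Θ₁ such that all components of 𝒢Θ₁ over these q are loose.

*Step 2: the rigid components.* Apply Corollary 4.2 to Θ₁ and to the entries of finitely many generators of each abelian H_q. This gives Θ₂ and n. Put Θ = Θ₁Θ₂. For rigid q, the n-th powers in H_q form a subgroup of finite index in Γ_q that acts trivially on tuples of ΘΩ. So there is a finite set T_q ⊆ Γ_q with p̄Γ_q = p̄T_q for all such tuples p̄. All top components of 𝒢Θ over non-rigid q are loose.

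*Step 3: enlarging the digraph.* Call a vertex of 𝒢Θ *high* if it is top and its tuple of positions is r₁-spread. We choose r₁ large enough to witness looseness of all the components just mentioned. By Lemma 3.3(ii), we can also ensure that high vertices are spread enough in ΘΩ for (G2), and for (G1) with all γ ∈ T_q.

We enlarge 𝒢Θ in two ways.

- From each high vertex (q,p̄) with q rigid, we add *shortcut* edges to the vertices (q,p̄γ), for γ ∈ T_q.
- For each top component over a non-rigid q, loose in coordinate i, we add a component of dimension k − 1, whose vertices we call *hubs*. Each high vertex is joined in both directions to the hub obtained by deleting its i-th position.

The enlarged digraph is basic. By (G1) and looseness, reachability between the old vertices is unchanged.

Let L consist of the hubs and the old vertices that are not high. We claim that any old path can be replaced by a path with the same ends in which at most B = 2|Q| + 2 consecutive vertices lie outside L.

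Consider a maximal run of high vertices over rigid components. If it starts over q, then by (G2) a shortcut leads from its first vertex to its last vertex over q. We take this shortcut and repeat from the next vertex. The run shrinks to at most 2|Q| vertices. Next, at each high vertex over a non-rigid component, we insert a visit to its hub and back. This proves the claim.

*Step 4: lowering the dimension.* Let E′ relate two vertices if a path of length at most B + 1 leads from the first to the second in the enlarged digraph. This relation is basic and reflexive. By the claim, reachability between old vertices is

$$E'\ \cup\ E'\circ(E'|_L)^*\circ E'. \tag{1}$$

A top vertex that is not high satisfies an equation xᵢ = x_jw with i ≠ j, or xᵢ = cw, where |w| ≤ r₁. So it is determined by this equation and k − 1 positions. Hence L is the image of a sort of dimension less than k under a basic map f.

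On this sort, put an edge from v to v′ when f(v) and f(v′) are related by E′. Since f is onto L and E′ is reflexive, reachability in this basic digraph is the inverse image under f of (E′|_L)\*. The induction hypothesis gives a tower Θ₃ that makes it basic. By (1) and Lemmas 2.1 and 3.3, reachability in 𝒢ΘΘ₃ is basic. □

**Proof of Theorem 3.4.** List the subformulas of φ so that each comes after its own subformulas. Start with any cover of the desired girth. We maintain a tower Θ such that all subformulas treated so far define in ΘΩ relations that are basic in Ω.

Atoms, connectives and quantifiers need no change of Θ, by Lemmas 2.1 and 3.3. Consider the transitive closure of ψ(ū,v̄,p̄), with parameters p̄. The edges from (ū,p̄) to (v̄,p̄) for which ψ holds in ΘΩ form a basic digraph. Lemma 6.3 gives a tower Θ′ that makes its reachability relation basic, and we replace Θ by ΘΘ′. The earlier relations remain basic by Lemmas 2.1 and 3.3, and the outermost cover is unchanged. □

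## 7. Inexpressibility

### 7.1. Parity and order

**Corollary 7.1 (Parity).** *No sentence of FO(TC) expresses in almost all frames that the size is even. No formula of FO(TC) defines, for suitable values of its parameters, a linear order in almost all frames.*

**Proof.** Suppose that φ expresses even size in all frames of girth greater than R. Take Θ from Theorem 3.4, of girth greater than R. By Lemma 2.1, φ has the same truth value in ΘΩ for almost all Ω. But |ΘΩ| is an odd multiple of |Ω|. By (F1) with p = 2 and p = 3, both parities occur among the frames of arbitrarily large girth. This is a contradiction.

A formula defining a linear order would express parity. One says that some parameters yield a linear order in which the last element is reached from the second by steps of two. □

**Proof of Theorem A.** A frame of girth at least three gives a simple connected graph of degree four. Order the neighbours of x as xa, xa⁻¹, xb, xb⁻¹. The graph and its local order are definable in the frame without quantifiers. So Corollary 7.1 applies. □

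### 7.2. Dynamic logic

We follow [HKT00], where equality is part of the language. The logic DL extends first-order logic by formulas ⟨α⟩φ, which state that some run of α ends in a state satisfying φ. Programs α are built from assignments and quantifier-free tests by composition, choice and iteration. In DL(bstk) they can also push, pop and test bits on a stack.

Every formula of DL translates into FO(TC), even if arbitrary formulas are allowed as tests and random assignments are added. A program becomes a formula that relates the initial and final values of its variables, and iteration becomes transitive closure.

The enumeration in the next proof is the standard one for recursive programs; see [Urz83, HKT00].

**Lemma 7.2 (Order).** *Some formula of DL(bstk) in the function symbols a and b, with free variables c, u and v, defines a linear order on every frame.*

**Proof.** Put e₀ = c. Let e_{n+1} be the first element of the list e₀a, e₀b, …, eₙa, eₙb that is not among e₀,…,eₙ. A nonempty subset of a finite frame that is closed under a and b is the whole frame. So this sequence lists every element exactly once.

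The following procedure maps eₙ to e_{n+1}, whenever the latter exists. Its recursive calls have arguments e_m with m < n, so its correctness follows by induction on n.

```
next(x) ::
  y := c;
  while true do
    for s in a, b do
      z := c;
      while z ≠ ys and z ≠ x do z := next(z) od;
      if z ≠ ys then return ys fi
    od;
    y := next(y)
  od
```

Let α be the program that sets z to c and then applies *next* until z equals u or v. Then ⟨α⟩(z = u) says that u does not come after v.

It remains to implement the recursion with a Boolean stack. Return addresses are blocks of bits. To save a value x, push a separator. Then repeatedly guess s ∈ {a,b}, replace x by xs⁻¹ and push s, and finally test that x = c. Here xs⁻¹ is found by following s from x around its cycle. To restore the value, start at c, and pop and apply letters until the separator is reached.

Some sequence of guesses succeeds, and every successful sequence restores the correct value. The resulting nondeterministic flowchart can be written as a regular program. □

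**Proof of Theorem B.** If the vocabulary has two unary function symbols, interpret them in a frame as a and b. Otherwise take a symbol f of arity at least two, and let f(x,y,…) be xa if x = y and xb if x ≠ y. In a frame of girth at least two we then have

$$xa=f(x,x,\dots,x),\qquad xb=f(x,xa,\dots,xa).$$

Interpret all constants as c, all other functions as first projections, and all relations other than equality as empty.

By Lemma 7.2, a formula of DL(bstk) defines a linear order in all these finite structures. An equivalent formula of DL, with rich tests and random assignments, would translate into a formula of FO(TC) that orders almost all frames. This contradicts Corollary 7.1. □

## 8. Extensions

### 8.1. Other moduli

For every m ≥ 2, divisibility of the size by m is also inexpressible. Replace the prime 3 in Lemmas 4.1 and 5.2 by a prime p that does not divide m, and choose K and P prime to m. All colour sets then have size prime to m instead of odd size, and the rest of the construction is unchanged.

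There are frames of arbitrarily large girth whose size is a power of p. There are also such frames whose size is divisible by m: intersect N in (F1) with the kernel of an epimorphism F → ℤ/m. So the proof of Corollary 7.1 applies.

### 8.2. Jumping automata

Acceptance by a nondeterministic jumping automaton with a fixed number of states and pebbles is expressible in FO(TC). So no such automaton decides the parity of the size on connected undirected graphs of degree four. By [HR13], these automata decide every property in nondeterministic logarithmic space on any family of connected graphs that they can order. Hence no such automaton orders all connected graphs of degree four.

## 9. Conclusion

We proved that transitive closure logic can neither count nor order the vertices of a connected locally ordered graph, and deduced that a Boolean stack increases the expressive power of nondeterministic dynamic logic. Both results follow from a transformation of the structures under which a given formula becomes quantifier-free.

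The transformation depends on the formula, and we made no attempt to keep it small. It would be interesting to know how fast the number of variables needed to order all frames of size n grows with n.
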